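\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\ddc}{dd^c}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Bp}{\mathbb{B}_{+}}
\newcommand{\sing}{\mathrm{sing}}

\begin{document}

\title[The converse to the Andreotti--Grauert theorem]
{The converse to the Andreotti--Grauert theorem\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a $q$-ample line bundle must be $q$-positive.
On smooth projective varieties of dimension $n$, this is so exactly for $q=0$ and $q=n-1$.
For $1\le p\le n-2$, every birational class contains a $p$-ample line bundle which is not even $\min(2p-1,n-2)$-positive, and $p$-positivity is not preserved by automorphisms of $\CC$.
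In the positive direction, the implication holds for nef line bundles and all $q$.
For big line bundles it holds exactly for $q=0$, $n-2$ and $n-1$.
\end{abstract}

\maketitle

\section{Introduction}
The ampleness of a line bundle can be read off either from its curvature or from the vanishing of cohomology.
Each description has a partial version, in which $q$ directions are allowed to be non-positive.
The purpose of this paper is to decide when the two partial versions agree.

Let $X$ be a connected compact complex manifold of dimension $n$, let $L$ be a line bundle on $X$, and let $0\le q\le n-1$.
Except in Section \ref{sec:torus}, $X$ is projective.
We put $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and write $c_1(L,h)$ for the curvature form of a smooth hermitian metric $h$.
Thus $\ddc\log|s|_h^2=-c_1(L,h)$ for a holomorphic section $s$ without zeros.

\begin{defi}
(1) $L$ is \textit{$q$-positive} if, for some smooth metric $h$, the form $c_1(L,h)$ has at least $n-q$ positive eigenvalues everywhere.

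(2) $L$ is \textit{$q$-ample} if every coherent sheaf $\mathcal F$ satisfies $H^i(X,\mathcal F\otimes L^m)=0$ for $i>q$ and $m\gg0$.
\end{defi}

By the theorem of Andreotti and Grauert \cite{AG62}, (1) implies (2).
Demailly, Peternell and Schneider asked about the converse.

\begin{prob}[\cite{DPS96}]\label{prob}
Is every $q$-ample line bundle $q$-positive?
\end{prob}

The answer is yes for $q=0$.
Matsumura \cite{Mat13} gave an affirmative answer on projective surfaces and for semi-ample line bundles.
Yang \cite{Yan19} extended the first result to $q=n-1$ in every dimension.
Ottem \cite{Ott12} found counterexamples for $n/2-1<q<n-2$.

More recently, Du and Xie \cite{DX26} disproved Griffiths' conjecture on ample vector bundles (see also \cite{OAI26}).
Building on their method, Liu and Wan \cite{LW26} found ample bundles $E$ of rank two on Hirzebruch surfaces for which the complement of the zero section in the projective completion of $E$ is not $2$-convex.
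It follows at once that the tautological bundle on the threefold of lines in $E$ is $1$-ample but not $1$-positive.
So the case $(n,q)=(3,1)$ is implicit in their work.

In Section \ref{sec:counter} we prove our main result.
It covers all the remaining pairs $(n,q)$, and shows that the two indices can be far apart.

\begin{theo}\label{main}
Let $1\le p\le n-2$, and put $q=\min(2p-1,\,n-2)$.

$\mathrm{(1)}$ Every smooth projective variety of dimension $n$ carries, after a sequence of blow-ups with smooth centres, a $p$-ample line bundle which is not $q$-positive.

$\mathrm{(2)}$ There are a $p$-positive line bundle on a smooth rational projective variety of dimension $n$, and a field automorphism $\sigma$ of $\CC$, such that the conjugate line bundle on the $\sigma$-conjugate variety is not $q$-positive.
\end{theo}

Note that $q\ge p$ here.
Together with Yang's theorem, (1) settles Problem \ref{prob} for projective manifolds.

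\begin{cor}\label{answer}
The converse of the Andreotti--Grauert theorem holds on all smooth projective varieties of dimension $n$ if and only if $q=0$ or $q=n-1$.
\end{cor}

By (2), in the other degrees no purely algebraic condition can characterize $q$-positivity.
If $n\le 2p+1$, the value $q=n-2$ in Theorem \ref{main} is optimal, again by Yang's theorem.
For $n\ge 2p+2$ we do not know whether $2p-1$ is optimal (see Problem \ref{open}).

The idea of deforming a split bundle to an ample one, while an analytic obstruction persists, is due to Du and Xie.
The obstructions in \cite{DX26} and \cite{LW26} are integral inequalities, and the ample bundles are found through moduli spaces.
We use instead the maximum principle for a function with corners, in the sense of \cite{DF85}, and an explicit family of bundles of any rank.

In Section \ref{sec:nef} we extend the semi-ample case \cite[Theorem 1.4]{Mat13} to all nef line bundles, together with a numerical criterion.

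\begin{theo}\label{nef}
Let $L$ be a nef and $A$ an ample line bundle on a smooth projective variety $X$.
Then the following conditions are equivalent.

$\mathrm{(A)}$ $L$ is $q$-positive.

$\mathrm{(B)}$ $L$ is $q$-ample.

$\mathrm{(C)}$ There is $\delta>0$ such that $(L\cdot A^q\cdot Z)\ge\delta\,(A^{q+1}\cdot Z)$ for every subvariety $Z$ of dimension $q+1$.
\end{theo}

In Section \ref{sec:big} we treat big line bundles.
We write $\Bp(L)$ for the non-ample locus (the augmented base locus).

\begin{theo}\label{big}
Let $L$ be a big $q$-ample line bundle on a smooth projective variety.
If $\dim\Bp(L)\le q+1$, then $L$ is $q$-positive.

The converse of the Andreotti--Grauert theorem holds for all big line bundles in dimension $n$ if and only if $q\in\{0,\,n-2,\,n-1\}$.
\end{theo}

In particular, it holds for big line bundles on threefolds.
In Section \ref{sec:torus} we show that without projectivity it fails for every $q\ge1$, already on surfaces.

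We use the following known facts on projective varieties.
\begin{itemize}
\item[(F1)] It suffices to test $q$-ampleness on the sheaves $A^{-j}$, $j\ge0$, for one ample $A$ \cite[Lemma 2.1]{Ott12}.
By the K\"unneth formula, the exterior product of a $p$-ample and a $p'$-ample line bundle is therefore $(p+p')$-ample.
By definition, $q$-ampleness passes to closed subschemes.
\item[(F2)] The $q$-ample classes form an open cone.
On a possibly singular variety of dimension $d$, a line bundle $L$ is $(d-1)$-ample if and only if $L^{-1}$ is not pseudo-effective \cite[Theorems 8.3 and 9.1]{Tot13}.
\item[(F3)] On a smooth variety of dimension $d$, a line bundle $L$ is $(d-1)$-positive if $L^{-1}$ is not pseudo-effective \cite{Yan19}.
\end{itemize}

\section{The maximum principle and counterexamples}\label{sec:counter}
In this section we prove Theorem \ref{main}.
We first describe the obstruction to $q$-positivity.

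\begin{defi}
An \textit{$\ell$-barrier} for $(L,h)$ consists of a continuous real function $\Psi$ on $X$, finitely many compact sets $K_i$ covering $X$, and smooth functions $\psi_i$ defined near $K_i$, with the following properties.

(a) $\psi_i\le\Psi$ near $K_i$, and $\psi_i=\Psi$ on $K_i$.

(b) $c_1(L,h)-\ddc\psi_i$ has at least $\ell$ negative eigenvalues at every point of $K_i$.
\end{defi}

\begin{lemm}\label{barrier}
Assume that $(L,h)$ has an $\ell$-barrier, where $\ell\ge1$.

$\mathrm{(1)}$ $L$ is not $(\ell-1)$-positive.

$\mathrm{(2)}$ Let $f:Y\to X$ be a generically finite surjective morphism from a smooth projective variety, and let $A'$ be ample on $Y$.
Then $f^*L^m\otimes A'$ is not $(\ell-1)$-positive for $m\gg0$.
\end{lemm}

\begin{proof}
(1) Let $he^{-\varphi}$ be any smooth metric.
Take a maximum point $x$ of $\varphi+\Psi$ and an index $i$ with $x\in K_i$.
By (a), $\varphi+\psi_i$ has a local maximum at $x$.
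Hence
$$c_1(L,h)+\ddc\varphi\le c_1(L,h)-\ddc\psi_i\quad\text{at }x.$$
By (b), the left side has at most $n-\ell$ positive eigenvalues.

(2) The pull-back of an ample line bundle by $f$ is big.
By Kodaira's lemma, there are an ample $A$ on $X$ and a non-zero section $s$ of $f^*A\otimes A'^{-1}$ which vanishes on the critical locus of $f$.
Fix a metric $h_A$ on $A$.
By (b) and compactness, for $m\gg0$ each form
$$\beta_i=c_1(A,h_A)+m\big(c_1(L,h)-\ddc\psi_i\big)$$
has at least $\ell$ negative eigenvalues on $K_i$.

Let $h'$ be any smooth metric on $M=f^*L^m\otimes A'$.
We regard $s$ as a section of $f^*(A\otimes L^m)\otimes M^{-1}$, and measure it with $h_A$, $h$ and $h'$.
Take a maximum point $y$ of $\log|s|^2+m\Psi\circ f$, and choose $i$ with $f(y)\in K_i$.
As in (1), we obtain $c_1(M,h')\le f^*\beta_i$ at $y$.
Since $s(y)\neq0$, the map $f$ is a local biholomorphism at $y$.
So $c_1(M,h')$ has at least $\ell$ negative eigenvalues there.
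\end{proof}

We now construct a family of vector bundles.
Fix $r\ge2$, and put $a=2r-1$ and $B=(\PP^1)^r$.
Let $H_i$ be the pull-back of $\OO(1)$ from the $i$-th factor, and let $\omega_i$ be its Fubini--Study curvature form.
Put $H=H_1\otimes\dots\otimes H_r$ and $\omega=\sum_i\omega_i$.

Let $V=V_1\oplus\dots\oplus V_r$ be an orthogonal sum of hermitian planes, where $V_i$ has the orthonormal basis $e_i,f_i$.
For each $i$, list the $2r-2$ vectors $e_j,f_j$ with $j\ne i$ as $g_{i,1},\dots,g_{i,a-1}$.
For $t\in\CC$ define $\gamma_i^t:H_i^{-a}\to V\otimes\OO_B$ by
$$\gamma_i^t=x_i^a\,e_i+y_i^a\,f_i+t\sum_{\nu=1}^{a-1}x_i^{a-\nu}y_i^{\nu}\,g_{i,\nu},$$
where $(x_i:y_i)$ are the coordinates on the $i$-th factor.
The sum of these maps is injective on every fibre for $t=0$, and hence for all $t$ in a disc $\Delta$ around $0$.
For $t\in\Delta$ we thus get a vector bundle $E_t$ of rank $r$:
$$0\longrightarrow\bigoplus_{i=1}^rH_i^{-a}\longrightarrow V\otimes\OO_B\longrightarrow E_t\longrightarrow0.$$
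Let $\pi:X_t\to B$ be the bundle of lines in $E_t$, and let $\tau\subset\pi^*E_t$ be the tautological line bundle.
The variety $X_t$ is rational of dimension $2r-1$.
For an integer $k\ge r+1$ we put
$$L_{t,k}=\tau^{k}\otimes\pi^*H^{-1}.$$

\begin{prop}\label{ample}
Let $t\in\Delta\setminus\{0\}$.

$\mathrm{(1)}$ $L_{t,k}$ is $(r-1)$-ample for every $k\ge r+1$.

$\mathrm{(2)}$ $L_{t,k}$ is $(r-1)$-positive if $k$ is sufficiently large, depending on $t$.
\end{prop}

\begin{proof}
Fix $i$.
Since $t\ne0$, the $a+1$ coefficients of $\gamma_i^t$ form a basis of $V$.
So $\xi\mapsto\xi\circ\gamma_i^t$ identifies $V^*$ with the space of binary forms of degree $a$.
The forms vanishing at a point of $\PP^1$ are the products of the corresponding linear form with the forms of degree $a-1$.
Hence the dual of the cokernel of $\gamma_i^t$ is isomorphic to $(H_i^{-1})^{\oplus a}$.
It follows that
\begin{equation}\label{quot}
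E_t\text{ is a quotient of }H_i^{\oplus a}\quad\text{for every }i.
\end{equation}

Let $|\cdot|_i$ be the metric on $E_t^*$ induced by $E_t^*\subset(H_i^{-1})^{\oplus a}$.
A local holomorphic section $\xi$ of $E_t^*$ without zeros satisfies $\ddc\log|\xi|_i^2\ge\omega_i$.
Therefore the hermitian metric $|\xi|^2=\sum_i|\xi|_i^2$ satisfies
$$\ddc\log|\xi|^2\ \ge\ \sum_i\frac{|\xi|_i^2}{|\xi|^2}\,\omega_i\ >\ 0 .$$
This means that the dual metric on $E_t$ is Griffiths positive.
The curvature of the induced metric on $\tau$ is then positive on the horizontal subspaces of $TX_t$, which have dimension $r$.
By compactness the same holds for $L_{t,k}$ when $k\gg0$.
This proves (2).

Let $P\to B$ be the bundle of one-dimensional quotients of $E_t$, and let $\zeta=\OO_P(1)$.
We omit pull-backs from $B$ in the notation.
The bundle $\zeta$ is ample since $E_t$ is Griffiths positive.
Each $\zeta\otimes H_i^{-1}$ is globally generated by \eqref{quot}.
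Hence
$$N=\zeta^k\otimes H^{-1}=\zeta^{k-r}\otimes\bigotimes_{i=1}^r(\zeta\otimes H_i^{-1})$$
is ample.

Every line bundle on $X_t$ has the form $\tau^j\otimes G$, where $G$ is a line bundle on $B$.
For $l\ge r$, the only non-zero direct image of $\tau^l$ is $R^{r-1}\pi_*\tau^l=S^{l-r}E_t\otimes\det E_t$.
So for $m\gg0$ we have
$$H^i(X_t,L_{t,k}^m\otimes\tau^j\otimes G)\cong H^{i-r+1}(P,N^m\otimes\zeta^{j-r}\otimes G\otimes\det E_t).$$
By Serre's theorem, the right side vanishes for $i>r-1$ and $m\gg0$.
Now (1) follows from (F1).
\end{proof}

The bound on $k$ in (1) does not depend on $t$.
The next proposition shows that the bound in (2) must depend on it.

\begin{prop}\label{obstruction}
Fix $k\ge r+1$.
If $|t|$ is sufficiently small, then $L_{t,k}$ has a metric with a $(2r-2)$-barrier.
\end{prop}

\begin{proof}
We identify $E_t$, as a smooth hermitian bundle, with the orthogonal complement in $V$ of the images of the $\gamma_i^t$.
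Let $\theta_t$ be the curvature form of the induced metric on $\tau$.
Then $L_{t,k}$ has a metric with curvature $k\theta_t-\omega$.
For a non-zero vector $v\in E_t$, let $v_i$ be its component in $V_i$, and put
$$w_i([v])=|v_i|^2/|v|^2 .$$
The $w_i$ are smooth functions on the total space of the family $(X_t)_{t\in\Delta}$, and $\sum_iw_i=1$.

Since $\theta_0$ is negative on the fibres of $\pi$, we can choose $0<\delta<1$ such that $\omega-\delta\theta_0>0$ on $X_0$.
On $X_t$ we define
$$\psi_i=(k-\delta)\log w_i,\qquad \Psi=\max_i\psi_i,\qquad K_i=\{w_i=\max\nolimits_jw_j\}.$$
We have $K_i\subset\{w_i\ge1/r\}$.
So $\Psi$ is finite and continuous, and (a) holds.

We check (b) first for $t=0$.
In this case $E_0$ is the orthogonal direct sum of the holomorphic line bundles $Q_i=(V_i\otimes\OO_B)/\gamma_i^0(H_i^{-a})$.
The curvature form $\eta_i$ of $Q_i$ is pulled back from the $i$-th factor of $B$.
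The function $w_i$ is the squared norm of the holomorphic map $\tau\to\pi^*Q_i$.
Hence $\ddc\log w_i=\theta_0-\eta_i$ on $\{w_i>0\}$, and there
$$k\theta_0-\omega-\ddc\psi_i=-(\omega-\delta\theta_0)+(k-\delta)\eta_i .$$
This form is negative definite on the kernel of the differential of the $i$-th projection $X_0\to\PP^1$.
That kernel has dimension $2r-2$.

The forms $k\theta_t-\omega-\ddc\psi_i$ on the fibres $X_t$ vary continuously on the set $\{w_i\ge1/r\}$, which is proper over $\Delta$.
So they have at least $2r-2$ negative eigenvalues on this set for all small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put
$$(r,b,c)=\begin{cases}(p+1,\ 0,\ n-2p-1)&\text{if }n\ge2p+1,\\ (n-p,\ 2p+1-n,\ 0)&\text{if }n\le2p.\end{cases}$$
Then $r\ge2$, and
$$2r-1+b+c=n,\qquad r-1+b=p,\qquad 2r-2+b=q+1 .$$
We consider
$$S_t=X_t\times\PP^b\times\PP^c,\qquad M_{t,k}=L_{t,k}\boxtimes\OO(-1)\boxtimes\OO(1).$$
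By Proposition \ref{ample} and (F1), the bundle $M_{t,k}$ is $p$-ample for $t\ne0$.
For fixed $t\ne0$ and $k\gg0$, it is $p$-positive.
For fixed $k$ and small $t$, the pull-back of the barrier of Proposition \ref{obstruction} is a $(q+1)$-barrier for the product metric, because $\PP^b$ adds $b$ negative eigenvalues.

(1) Fix $k=r+1$ and a small $t\neq0$.
Since $S_t$ is rational, any smooth projective $n$-fold has a dominant rational map to $S_t$.
Resolving this map by blow-ups, we get a generically finite surjective morphism $f:Y\to S_t$.
Let $A'$ be ample on $Y$.
The bundle $f^*M_{t,k}^m\otimes A'$ is the restriction of $M_{t,k}^m\boxtimes A'$ to the graph of $f$.
By (F1), it is $p$-ample for all $m\ge1$.
By Lemma \ref{barrier} (2), it is not $q$-positive for $m\gg0$.

(2) Choose a transcendental $t_1\in\Delta$, and then $k$ such that $M_{t_1,k}$ is $p$-positive.
For this $k$, choose a transcendental $t_2$ so small that $M_{t_2,k}$ has a $(q+1)$-barrier.
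By Lemma \ref{barrier} (1), this bundle is not $q$-positive.
There is an automorphism $\sigma$ of $\CC$ with $\sigma(t_1)=t_2$.
The maps $\gamma_i^t$ have coefficients in $\mathbb Z[t]$, so the conjugate of $(S_{t_1},M_{t_1,k})$ is $(S_{t_2},M_{t_2,k})$.
\end{proof}

\section{The generalized Monge--Amp\`ere equation and nef line bundles}\label{sec:nef}
In this section we prove Theorem \ref{nef}.
In \cite[Theorem 2.1]{Mat13}, one positive eigenvalue is produced by adding a K\"ahler form, solving a Monge--Amp\`ere equation, and subtracting the K\"ahler form again.
We follow this scheme with an equation which controls the $q+1$ smallest eigenvalues.

\begin{theo}[\cite{DP21}, \cite{Yau78}]\label{DP}
Let $\omega$ be a K\"ahler form and $\alpha$ a K\"ahler class on a smooth projective variety $X$ of dimension $n$.
Let $1\le s\le n$ and $c>0$.
Assume that
$$(\alpha^d\cdot W)>c\,(\alpha^{d-s}\cdot\{\omega\}^s\cdot W)$$
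for every subvariety $W$ of dimension $d\ge s$, including $W=X$.
Then there are a K\"ahler form $\Omega\in\alpha$ and a constant $c'>0$ such that
$$\Omega^n=c\,\Omega^{n-s}\wedge\omega^s+c'\omega^n .$$
\end{theo}

The constant $c'$ is determined by integration, and it is positive by the case $W=X$.
For $s=n$ the statement is Yau's theorem.
For $s<n$ it is a special case of the theorem of Datar and Pingali \cite[Theorem 1.1]{DP21}.
Their numerical condition for $W$ of codimension $j\le n-s$ reads
$$\tbinom nj(\alpha^d\cdot W)>c\tbinom{n-s}j(\alpha^{d-s}\cdot\{\omega\}^s\cdot W),$$
which follows from ours.
For $j>n-s$ their condition holds because $\alpha$ is K\"ahler.

\begin{proof}[Proof of Theorem \ref{nef}]
The implication from (A) to (B) is the Andreotti--Grauert theorem.

Assume (B).
By (F2), the class $L-\delta_0A$ is $q$-ample for some rational $\delta_0>0$.
Let $Z$ be a subvariety of dimension $q+1$.
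Again by (F2), the class $\delta_0A-L$ is not big on $Z$.
Siu's criterion \cite[Theorem 2.2.15]{Laz04} says that a difference $D-D'$ of nef classes in dimension $d$ is big if $(D^d)>d\,(D^{d-1}\cdot D')$.
Hence
$$\delta_0\,(A^{q+1}\cdot Z)\le(q+1)\,(L\cdot A^q\cdot Z),$$
and (C) holds.

Assume (C).
Fix a K\"ahler form $\omega\in c_1(A)$ and a rational number $\varepsilon$ with $0<\varepsilon<\delta/\binom n{q+1}$.
The class $\alpha=L+\varepsilon A$ is ample.
Let $W$ be a subvariety of dimension $d\ge q+1$.
Then $\alpha^{d-q-1}\cdot W$ is represented by a non-zero effective $\mathbb Q$-cycle $Z$ of dimension $q+1$.
Since $L$ is nef, all terms in the expansion of $(\alpha^{q+1}\cdot Z)$ are non-negative.
Applying (C) to the components of $Z$, we get
\begin{align*}
(\alpha^d\cdot W)=(\alpha^{q+1}\cdot Z)&\ge\varepsilon^q(L\cdot A^q\cdot Z)+\varepsilon^{q+1}(A^{q+1}\cdot Z)\\
&>\delta\varepsilon^q\,(\alpha^{d-q-1}\cdot A^{q+1}\cdot W).
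\end{align*}
So Theorem \ref{DP} applies with $s=q+1$ and $c=\delta\varepsilon^q$.

Let $\lambda_1\ge\dots\ge\lambda_n>0$ be the eigenvalues of the solution $\Omega$ with respect to $\omega$.
Dividing the equation by $\Omega^n$, we find
$$1>\delta\varepsilon^q\binom n{q+1}^{-1}\sum_{|I|=q+1}\ \prod_{i\in I}\frac1{\lambda_i}.$$
The term with $I=\{n-q,\dots,n\}$ gives
$$\lambda_{n-q}^{\,q+1}\ge\lambda_{n-q}\cdots\lambda_n>\delta\varepsilon^q\binom n{q+1}^{-1}>\varepsilon^{q+1}.$$
Thus $\Omega-\varepsilon\omega$ has at least $n-q$ positive eigenvalues everywhere.
This form represents $c_1(L)$.
By the $\partial\bar\partial$-lemma, it is the curvature of a metric on $L$.
\end{proof}

\section{The non-ample locus and big line bundles}\label{sec:big}
In this section we prove Theorem \ref{big}.
Fix a metric $h$ on $L$, and put $\Theta_\varphi=c_1(L,h)+\ddc\varphi$.
We call a smooth function $\varphi$ on $X$ \textit{good} at a point if $\Theta_\varphi$ has at least $n-q$ positive eigenvalues there.
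This is an open condition.

We use two known reductions to the non-ample locus of a big line bundle $L$.
By \cite[Theorem 4.1]{Mat13}, $L$ is $q$-positive if some function is good at all points of $\Bp(L)$.
By Brown's theorem \cite{Bro12}, $L$ is $q$-ample if its restriction to $\Bp(L)$ is $q$-ample.

For a reduced closed subscheme $W\subset X$, take sections $s_j$ of a hermitian ample line bundle which generate the ideal of $W$, and put $\rho_W=\sum_j|s_j|^2$.
At the points of $W$ the form $\ddc\rho_W$ is semi-positive, and at a smooth point $x$ of $W$ its kernel is $T_xW$.
Outside $W$, the form $\ddc\log\rho_W$ is bounded below by a smooth form on $X$.
The next lemma is a variant of \cite[Lemma 4.3]{Mat13}.

\begin{lemm}\label{normal}
Let $\varphi$ be good on an open set $U\supset W_{\sing}$.
Assume that, at each $x\in W\setminus U$, the restriction of $\Theta_\varphi$ to $T_xW$ has at least $\dim_xW-q$ positive eigenvalues.
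Then $\varphi+C\rho_W$ is good on $W$ for $C\gg0$.

In particular, if $\dim W\le q$, then some function is good on $W$.
\end{lemm}

\begin{proof}
At a point of $W$, goodness is preserved when $C$ increases.
So the function is good on $W\cap U$ for all $C\ge0$.
At $x\in W\setminus U$, take a maximal positive subspace of $T_xW$ and add a complement of $T_xW$ in $T_xX$.
The sum has dimension at least $n-q$, and $\Theta_\varphi+C\ddc\rho_W$ is positive on it for large $C$.
By the compactness of $W\setminus U$, one value of $C$ works at all points.
The last assertion follows by induction on $\dim W$, applying the induction hypothesis to $W_{\sing}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big}]
Put $Z=\Bp(L)$ with the reduced structure, and assume that $\dim Z\le q+1$.
Let $W$ be the union of $Z_{\sing}$ and the components of $Z$ of dimension at most $q$.
Then $Z^\circ=Z\setminus W$ is smooth of pure dimension $q+1$, or empty.
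By Lemma \ref{normal}, there is a function $\varphi_0$ which is good on a neighbourhood $U$ of $W$.
We may thus assume that $Z^\circ\ne\emptyset$.
The restriction of $\Theta_{\varphi_0}$ to $Z^\circ\cap U$ has a positive eigenvalue everywhere, because $(n-q)+(q+1)>n$.

We first construct a second function on $Z^\circ$.
Let $\mu:\widetilde Z\to Z$ be the disjoint union of projective resolutions of the $(q+1)$-dimensional components, chosen to be an isomorphism over $Z^\circ$.
By (F2), $L^{-1}$ is not pseudo-effective on any of these components.
Hence $\mu^*L^{-1}$ is not pseudo-effective on any component of $\widetilde Z$.
By (F3), there is a smooth function $u$ on $\widetilde Z$ such that $\mu^*c_1(L,h)+\ddc u$ has a positive eigenvalue everywhere.
For small $\varepsilon>0$, put $v=u+\varepsilon\log\rho_W$ on $Z^\circ$.
Then $\Theta_v$ has a positive eigenvalue at every point of $Z^\circ$, and $v$ tends to $-\infty$ along $W$.

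Next we glue $v$ to $\varphi_0$, smoothing the corner in the manner of \cite{DF85}.
By Sard's theorem, we can choose a large constant $C$ such that $0$ is a regular value of $g=v-\varphi_0+C$ and $\{g\le1\}\subset U$.
The set $\{g\ge-1\}$ is compact in $Z^\circ$.
Take a smooth convex function $\chi$ with $\chi(s)=0$ for $s\le-1$, $\chi(s)=s$ for $s\ge1$, and $\chi''>0$ on $(-1,1)$.
For small $\eta>0$, put $\varphi_\eta=\varphi_0+\eta\chi(g/\eta)$ on $Z^\circ$.
With $\chi'$ and $\chi''$ evaluated at $g/\eta$, we have
$$\Theta_{\varphi_\eta}=(1-\chi')\Theta_{\varphi_0}+\chi'\Theta_v+\eta^{-1}\chi''\,dg\wedge d^cg\quad\text{on }Z^\circ .$$

We claim that this form has a positive eigenvalue everywhere if $\eta$ is small.
This is clear where $|g|\ge\eta$.
Fix $0<\eta_0\le1$ such that $dg\ne0$ on the compact set $K=\{|g|\le\eta_0\}$.
Both $\Theta_{\varphi_0}$ and $\Theta_v$ have a positive eigenvalue on $K$.
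So there is $\kappa>0$, independent of $\eta$, such that the sum of the first two terms has one at the points of $K$ where $\chi'\notin[\kappa,1-\kappa]$.
The last term is semi-positive, so the claim holds at these points.
Where $\chi'\in[\kappa,1-\kappa]$, the value $\chi''$ is bounded below by a positive constant.
There the trace of the whole form is positive for small $\eta$.
This proves the claim.

The function $\varphi_\eta-\varphi_0$ has compact support in $Z^\circ$.
Hence $\varphi_\eta$ extends to a smooth function on $X$ which equals $\varphi_0$ near $W$.
Lemma \ref{normal}, applied to $Z$, now gives a function which is good on $Z$.
Therefore $L$ is $q$-positive.

Since $\dim\Bp(L)\le n-1$, the converse holds for big line bundles when $q\ge n-2$.
It also holds for $q=0$.
It remains to give a counterexample for $1\le q\le n-3$.
By Theorem \ref{main}, there is a $q$-ample line bundle $M$ on a smooth projective variety $S$ of dimension $n-1$ which is not $q$-positive.
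Take an ample $A$ on $S$ such that $M+A$ is ample; we now use additive notation.

Let $\pi:X\to S$ be the bundle of one-dimensional quotients of $\OO_S\oplus A$, let $\zeta=\OO_X(1)$, and let $S_0$ be the section given by the quotient $\OO_S$.
Then $\zeta$ is nef and $\pi$-ample, $\zeta|_{S_0}$ is trivial, and $\zeta=S_0+\pi^*A$.
Put $L=\pi^*M+\zeta$.
For a rational number $s<1$ close to $1$, we have
$$L=\big(\pi^*(M+sA)+(1-s)\zeta\big)+sS_0,$$
and the class in brackets is ample.
So $L$ is big and $\Bp(L)\subset S_0$.
Since $L|_{S_0}\cong M$, Brown's theorem shows that $L$ is $q$-ample.
But $L$ is not $q$-positive, because $q$-positivity passes to submanifolds.
\end{proof}

\section{Relations with the projectivity assumption}\label{sec:torus}
Problem \ref{prob} makes sense on every compact complex manifold.
In an early arXiv version of \cite{Yan19}, it was conjectured that the case $q=n-1$ holds in this generality.
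The following example shows that it does not, and that Matsumura's theorem does not extend to K\"ahler surfaces.
The use of the Bando--Siu theorem in the proof follows Voisin \cite{Voi02}.

\begin{prop}\label{torus}
Let $T$ be a very general complex torus of dimension $n\ge2$, and let $L\in\mathrm{Pic}^0(T)$ have infinite order.
Then $L$ is $1$-ample but not $(n-1)$-positive.
\end{prop}

\begin{proof}
The curvature of any metric on $L$ has the form $\ddc\varphi$.
It has no positive eigenvalue at a maximum point of $\varphi$.

A very general torus has no non-zero rational Hodge class of degree $2j$ for $0<j<n$.
Hence its proper closed analytic subsets are finite, and every coherent sheaf has $c_1=0$.
In particular, every torsion-free sheaf is slope semistable.
So every coherent sheaf has a finite filtration whose quotients either have finite support, or are torsion-free and stable of slope $0$.

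It suffices to show that $H^i(T,\mathcal G\otimes L^m)=0$ for $i\ge2$ and $m\gg0$ when $\mathcal G$ is stable.
Since $\mathcal G^{**}/\mathcal G$ has finite support, we may assume that $\mathcal G$ is reflexive.

If $n=2$, then $H^2(T,\mathcal G\otimes L^m)$ is dual to $\mathrm{Hom}(\mathcal G,L^{-m})$.
By stability, it vanishes unless $\mathcal G\cong L^{-m}$.
If $n\ge3$, then also $c_2(\mathcal G)=0$.
A stable reflexive sheaf with $c_1=c_2=0$ is a unitary flat vector bundle \cite{BS94}.
Since $\pi_1(T)$ is abelian and $\mathcal G$ is stable, it is a flat line bundle.
So all the groups $H^i(T,\mathcal G\otimes L^m)$ vanish unless $\mathcal G\cong L^{-m}$.
In both cases, at most one value of $m$ is excluded.
\end{proof}

Thus, on compact K\"ahler manifolds, $p$-ampleness with $p\ge1$ does not imply $q$-positivity for any $q\le n-1$.
On projective manifolds, Theorem \ref{main} and Yang's theorem determine the exact loss when $n\le2p+1$.
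For larger $n$ we have only shown that the index can increase from $p$ to $2p$, and we leave the following question open.

\begin{prob}\label{open}
Let $n\ge2p+2$ and $p\ge1$.
Is every $p$-ample line bundle on a smooth projective variety of dimension $n$ necessarily $2p$-positive?
\end{prob}

\end{document}
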